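\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\arccot}{\operatorname{arccot}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\Xr}{X_{\rm reg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]

\begin{document}

\title[Uniform higher order estimates]{Uniform higher order estimates: subsolutions and fully nonlinear equations on singular K\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
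Gradient and second order estimates are established for concave fully nonlinear elliptic equations admitting a ${\mathcal C}$-subsolution, with constants which survive the degeneration of the background K\"ahler metric. As a consequence, these equations are solved on compact normal K\"ahler spaces with arbitrary singularities. The solution is bounded, smooth on the regular locus, and unique up to a constant. The result covers the complex Hessian and Hessian quotient equations, the supercritical deformed Hermitian-Yang-Mills equation, and the Monge-Amp\`ere equation for $(n-1)$-plurisubharmonic functions.
\end{abstract}

\maketitle

\section{Introduction}

Yau's solution of the Calabi conjecture \cite{Y} has been extended along two lines. One keeps the manifold smooth and changes the equation. It has led to the theory of ${\mathcal C}$-subsolutions of B. Guan \cite{Gu} and G. Sz\'ekelyhidi \cite{Sz}, which treats a large class of concave equations at once. The other keeps the Monge-Amp\`ere equation and allows the space to be singular. It has led, through Ko\l odziej's estimate \cite{K}, to bounded solutions on singular K\"ahler varieties which are smooth on the regular locus \cite{EGZ, P}. B. Guo and D. H. Phong \cite{GP} took a first step towards joining the two, by showing that a subsolution gives an $L^\infty$ bound which persists when the background metric degenerates. Such a bound does not by itself produce a classical solution on any open subset of the limit, so one would like to know whether a subsolution also controls the derivatives. We show that it does, and we deduce an existence theorem on every compact normal K\"ahler space.

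\medskip
The equations are the following. Let $\omega$ be a K\"ahler metric on a complex manifold of dimension $n\ge 2$, and let $\chi$ be a real $(1,1)$-form, which need not be closed. Write $\chi_u=\chi+\ddbar u$, and let $\lambda[\alpha]$ be the vector of eigenvalues of a real $(1,1)$-form $\alpha$ relative to $\omega$. Given a smooth function $h>0$, we study
\begin{equation}\label{main}
F(\chi_u):=f(\lambda[\chi_u])=h
\end{equation}
for functions $u$ which are {\em admissible}, that is, $\lambda[\chi_u]\in\Gamma$. Throughout the paper we assume:

\smallskip
(i): $\Gamma$ is an open convex symmetric cone which contains the positive orthant $\Gamma_n$ and is contained in $\{\sum\lambda_i>0\}$;

(ii): $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ is symmetric, $f_i=\partial f/\partial\lambda_i>0$ in $\Gamma$, and $f=0$ on $\partial\Gamma$;

(iii): $f$ is concave and homogeneous of degree one, and $f(\one)=1$, where $\one=(1,\dots,1)$.

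\smallskip
\noindent Let $F^{i\bar j}$ denote the derivative of $F$. For $\lambda[\alpha]\in\Gamma$ and $\lambda[\beta]\in\overline\Gamma$, condition (iii) gives
\begin{equation}\label{conc}
\begin{gathered}
F(\alpha+\beta)\ge F(\alpha)+F(\beta),\qquad F(\alpha)\le \tfrac1n\tr_\omega\alpha,\\
F^{i\bar j}(\alpha)\beta_{i\bar j}\ge F(\beta),\qquad F^{i\bar j}(\alpha)\alpha_{i\bar j}=F(\alpha).
\end{gathered}
\end{equation}
Some operators satisfy in addition, for a constant $c_0>0$,
\begin{equation}\label{det}
f(\lambda)\ge c_0(\lambda_1\cdots\lambda_n)^{1/n}\quad\mbox{on }\Gamma_n.
\end{equation}
This follows from the structural condition of \cite{GPT}. It holds for the Hessian equations, and fails for the $J$-equation. Without it we need a subsolution. The next definition is a quantitative form of that of an admissible ${\mathcal C}$-subsolution in \cite{Sz}, with the potential of the subsolution absorbed in $\chi$.

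\begin{definition}\label{sub}
The form $\chi$ is {\em $\delta$-admissible} if $\lambda[\chi]-\delta\one\in\overline\Gamma$ everywhere. It is a {\em $(\delta,R)$-subsolution for $h$} if, moreover,
$$f(\lambda[\chi]-\delta\one+Re_i)\ge h+\delta$$
everywhere, for each of the standard basis vectors $e_1,\dots,e_n$ of ${\mathbb R}^n$.
\end{definition}

For the Monge-Amp\`ere equation the background metric enters only through its volume form, so derivatives can be measured with a fixed metric, using Tsuji's weight \cite{Ts}. For the $J$-equation, certain degenerate backgrounds were treated by Song-Weinkove \cite{SW2} and T\^o \cite{To}. The recent work on boundary cases of that equation, such as \cite{FM, L}, concerns a degenerating subsolution and a fixed smooth background. We know of no earlier regularity theorem on singular varieties for general $f$, or even for the $k$-Hessian equation with $1<k<n$. There are two obstacles. The curvature of $\omega$, which is unbounded, enters the estimates at top order. Also, the usual gradient bound is obtained by a blow-up argument \cite{DK, Sz} from the scale invariant estimate of Hou-Ma-Wu \cite{HMW}, and weights spoil this invariance.

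For a fixed background, the blow-up argument has recently been avoided by Guo-Song \cite{GS2}, who use a stability argument going back to Cheng-Xu \cite{CX}, and in related work of Chu-Liu \cite{CL} and Huang-Zhang-Zhang \cite{HZZ}. We owe to these works the idea of combining stability with the maximum principle. Here we show that a weighted gradient bound passes from one solution to any other which is close to it in $L^1$, {\em without any loss in the weight}. We then join the given solution to the function $0$ by a chain of such steps. Compactness and connectedness bound the length of the chain independently of the metric. As for the curvature, on a resolution it is bounded below by the complex Hessian of a weight, in the spirit of Guenancia-P\u aun \cite{GuP}.

\medskip
The uniform estimates are Theorem \ref{thm1}, proved in Section 2. The existence and uniqueness theorem on singular varieties is Theorem \ref{thm2}, proved in Section 3. Section 4 applies it to the equations listed in the abstract.

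\section{The degenerating K\"ahler case}

In this section $(Y,\omega_Y)$ is a compact connected K\"ahler manifold with $\int_Y\omega_Y^n=1$, and $|S|$ is the $\omega_Y^n$-measure of a set $S$. For a K\"ahler metric $\omega$ and a function $\nu\ge0$, put
$$V_\omega=\int_Y\omega^n,\qquad \nu_\omega=\frac{\omega^n}{V_\omega\,\omega_Y^n},\qquad \cN_p(\nu)=\int\nu\log^p(e+\nu)\,\omega_Y^n .$$
Fix $p>n$, $K\ge1$, and a continuous function $\gamma\ge0$ whose zero set has Hausdorff dimension less than $2n-1$. Up to a change of constants, the class of backgrounds used in \cite{GPSS, GP} is
$$\cW=\big\{\omega\mbox{ K\"ahler}:\ [\omega]\cdot[\omega_Y]^{n-1}\le K,\ \ \cN_p(\nu_\omega)\le K,\ \ \nu_\omega\ge\gamma\big\}.$$

Let $\omega\in\cW$. Norms, covariant derivatives and the curvature $\Rm$ refer to $\omega$. Let $U\subset Y$ be open, and let $\Psi\le0$ be a smooth function on $U$ whose superlevel sets are compact. Put $\rho=e^{-\Psi}\ge1$. We assume that on $U$, for all $(1,0)$-vectors $\xi,\xi'$,
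\begin{equation}\label{W1}
\theta:=K\omega+\ddbar\Psi\ge0,\qquad \Rm(\xi,\bar\xi,\xi',\bar\xi')\ge-\theta_{i\bar j}\xi^i\bar\xi^j\,|\xi'|^2,
\end{equation}
and that
\begin{equation}\label{W2}
|\Rm|+|\nabla\Psi|+|\nabla\chi|+|\nabla^2\chi|+h^n+|\nabla h|+|\nabla^2h|\le K\rho.
\end{equation}
Here $\chi$ and $h>0$ are smooth on $Y$, the form $\chi$ is $\delta$-admissible, and $-K\omega\le\chi\le K\omega$. Finally, we assume one of the following:

\smallskip
(S): $\chi$ is a $(\delta,R)$-subsolution for $h$;

(D): $f$ satisfies \eqref{det}, and $\cN_p(h^n\nu_\omega)\le K$.

\smallskip
\noindent A constant is called {\em uniform} if it depends only on $Y,\omega_Y,f,p,\gamma,K,\delta,R$.

\begin{theorem}\label{thm1}
Under these assumptions there is a uniform constant $C$ such that every smooth admissible solution of \eqref{main} with $\sup_Yu=0$ satisfies $|u|\le C$ on $Y$, and
$$|\nabla u|\le C\rho,\qquad |\ddbar u|\le C\rho^{\,n+5}\qquad\mbox{on }U.$$
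\end{theorem}

The bound on $|u|$ is essentially that of \cite{GP, GPT}, and it comes out of the argument which we need for stability. The proof of the theorem requires several lemmas. The first collects two known facts.

\begin{lemma}[\cite{GPSS}]\label{known}
{\rm (a)} Let $q>n$. If $\omega$ and $\omega'=\omega+\ddbar\psi$ are K\"ahler metrics, and $[\omega]\cdot[\omega_Y]^{n-1}$, $\cN_q(\nu_\omega)$ and $\cN_q(\nu_{\omega'})$ are at most $K'$, then $\operatorname{osc}\psi\le C(Y,\omega_Y,q,K')$.

{\rm (b)} If $\omega\in\cW$, $\Delta_\omega u\ge-1$ and $\sup_Yu=0$, then $V_\omega^{-1}\int_Y|u|\,\omega^n$ is uniformly bounded.
\end{lemma}

Part (a) is Ko\l odziej's estimate, in the form which is uniform in the class \cite{K, BEGZ, GPSS}. Part (b) follows from the bound for the Green's function in \cite{GPSS}; see also \cite[Lemma 2.4]{GP}.

The next lemma is a comparison with an auxiliary Monge-Amp\`ere equation, in the spirit of \cite{GPT, GL}.

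\begin{lemma}\label{aux}
There is a uniform constant $C_1$, and for each $b\ge1$ a number $m(b)>0$ depending only on $b$ and the parameters above, with the following property. Let $\omega\in\cW$. Let $\phi$ and $\nu\ge0$ be smooth functions on an open subset of $Y$, such that $\cN_p(\nu)\le K$ and $\phi$ has compact sublevel sets. Assume that
\begin{equation}\label{contact}
(\omega+\ddbar\phi)^n\le bV_\omega\,\nu\,\omega_Y^n\quad\mbox{wherever }\ \omega+\ddbar\phi\ge0 .
\end{equation}
If $|\{\phi<s\}|\le m(b)$ for some $s\in{\mathbb R}$, then $\phi\ge s-C_1$.
\end{lemma}

\noindent{\em Proof of Lemma \ref{aux}.} Fix $q\in(n,p)$. Splitting a set $S$ according to whether $\nu\le T$ or $\nu>T$, we find
$$\int_Sb\nu\log^q(e+b\nu)\,\omega_Y^n\le C(b,T)|S|+C(b)K\log^{q-p}(e+T).$$
So we can choose $m(b)$ such that the left side is at most $\frac12$ when $|S|\le m(b)$. Let $\zeta$ be a smooth function of $\phi$ with values in $[0,1]$, equal to $1$ where $\phi\le s-1$ and to $0$ where $\phi\ge s$. Then $\zeta\nu$ extends by zero to a smooth function on $Y$. There is $c\in[\frac12,1]$ such that $\nu'=b\zeta\nu+c$ has integral $1$, and $\cN_q(\nu')\le C(q)$. By \cite{Y} there is a K\"ahler metric with
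$$(\omega+\ddbar\psi)^n=V_\omega\,\nu'\omega_Y^n.$$
Lemma \ref{known}(a) bounds $\operatorname{osc}\psi$ independently of $b$. At a minimum point $x_0$ of $\phi-\psi$ we have $\omega+\ddbar\phi\ge\omega+\ddbar\psi>0$, so \eqref{contact} gives $b\nu\ge\nu'$ there. Hence $\zeta(x_0)<1$ and $\phi(x_0)>s-1$. It follows that $\phi\ge s-1-\operatorname{osc}\psi$. \hfill Q.E.D.

\medskip
To verify \eqref{contact} we use an elementary inequality. If $\lambda[\alpha]\in\overline\Gamma$, $P\ge0$ and $\tr_\omega P\ge T>0$, then
\begin{equation}\label{rank}
F(\alpha+P)\ge\min_if(\lambda[\alpha]+Te_i).
\end{equation}
Indeed, by the min-max principle the ordered eigenvalues satisfy $\lambda[\alpha+P]=\lambda[\alpha]+\mu$, with $\mu_i\ge0$ and $\sum\mu_i\ge T$, and $f$ is increasing and concave.

\begin{lemma}\label{point}
Let $\chi$ be $\delta$-admissible, and let $u,v$ be admissible, with $F(\chi_u)=h$ and $F(\chi_v)=h'$. For $0<t\le1$ set
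\begin{equation}\label{phi}
\phi=\frac{u-(1-t)v}{t\delta},\qquad P=\omega+\ddbar\phi .
\end{equation}
The following hold at every point where $P\ge0$.

{\rm (a)} If $\chi$ is a $(\delta,R)$-subsolution for $h$ and $(1-t)(h-h')<t\delta$, then $P^n\le(R/\delta)^n\omega^n$.

{\rm (b)} If \eqref{det} holds, then $P^n\le(c_0t\delta)^{-n}h^n\omega^n$. The factor $t$ can be omitted if $h'=h$.
\end{lemma}

\noindent{\em Proof of Lemma \ref{point}.} We have $\chi_u=(1-t)\chi_v+t(\chi-\delta\omega+\delta P)$. By \eqref{conc},
$$F(\chi-\delta\omega+\delta P)\le h+\frac{1-t}{t}(h-h')\le\frac ht .$$
In case (a) the middle term is less than $h+\delta$, so $\delta\tr_\omega P<R$ by \eqref{rank}. In case (b) the left side is at least $F(\delta P)\ge c_0\delta(P^n/\omega^n)^{1/n}$. \hfill Q.E.D.

\medskip
Fix $\omega,\chi,\Psi$ and one of the cases (S), (D). Let $\cS$ be the set of all pairs $(u,h)$ which satisfy the hypotheses of Theorem \ref{thm1}, except possibly the bound on $\nabla^2h$. In case (S) define
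$$d\big((u,h),(v,h')\big)=\int_Y|u-v|\,\omega_Y^n+\sup_Y|h-h'|.$$
In case (D) define $d$ by the first term alone.

\begin{lemma}\label{stab}
{\rm (a)} There is a uniform $C_0$ such that $-C_0\le u\le0$ for all $(u,h)\in\cS$.

{\rm (b)} For each $\eta>0$ there is $d_0>0$, depending only on $\eta$ and the parameters, such that $|u-v|\le\eta$ for any two pairs $(u,h),(v,h')\in\cS$ at distance at most $d_0$.

{\rm (c)} The functions $u$ with $(u,h)\in\cS$ lie in a compact subset of $L^1(\omega_Y^n)$ which depends only on the parameters.
\end{lemma}

\noindent{\em Proof of Lemma \ref{stab}.} We use Lemma \ref{aux} with $\nu=\nu_\omega$ in case (S), and $\nu=h^n\nu_\omega$ in case (D).

(a) Admissibility gives $\Delta_\omega u\ge-nK$. By Lemma \ref{known}(b), $|\{u<-s\}|\le|\{\gamma<\tau\}|+C/(s\tau)$ for all $s,\tau>0$. Thus this measure tends to zero uniformly as $s\to\infty$. Apply Lemma \ref{point} with $t=1$, and then Lemma \ref{aux} to $\phi=u/\delta$.

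(b) Choose $t\in(0,1)$ with $t(C_0+1+\delta C_1)\le\eta$, and define $\phi$ by \eqref{phi}. If $d_0\le t\delta$, Lemma \ref{point} gives \eqref{contact} with some $b=b(t)$. The set $\{\phi<-(C_0+1)/\delta\}$ is contained in $\{u-v<-t\}$, so its measure is at most $d_0/t$. If also $d_0\le t\,m(b)$, Lemma \ref{aux} yields
$$u-v\ge t\delta\phi\ge-t(C_0+1+\delta C_1)\ge-\eta .$$
Now exchange $u$ and $v$.

(c) Multiplying $-\Delta_\omega u\le nK$ by $u+C_0$ and integrating gives $\int|\nabla u|^2\nu_\omega\,\omega_Y^n\le C$. Since $|\nabla u|_{\omega_Y}^2\le|\nabla u|^2\tr_{\omega_Y}\omega$,
$$\int_Y\sqrt\gamma\,|\nabla u|_{\omega_Y}\,\omega_Y^n\le\Big(\int_Y|\nabla u|^2\nu_\omega\,\omega_Y^n\Big)^{1/2}\Big(\int_Y\tr_{\omega_Y}\omega\ \omega_Y^n\Big)^{1/2}\le C .$$
Hence the functions $u$ are bounded in $L^\infty$, and in $W^{1,1}_{\rm loc}$ of the open set $\{\gamma>0\}$, which has full measure. Rellich's theorem gives the claim. \hfill Q.E.D.

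\medskip
We now fix the notation for the maximum principle. Let $(u,h)\in\cS$ and $L=F^{i\bar j}(\chi_u)\partial_i\partial_{\bar j}$. At a given point of $U$ we use normal coordinates for $\omega=\sqrt{-1}g_{i\bar j}dz^i\wedge d\bar z^j$ in which $\chi_u$ is diagonal, with entries $\lambda_1\ge\dots\ge\lambda_n$. Then $F^{i\bar j}=f_i\delta_{ij}$, where $f_1\le\dots\le f_n$, and $\cF:=\sum f_i\ge1$ by \eqref{conc}. Note that
$$L\Psi=\sum f_i\theta_{i\bar i}-K\cF.$$

Let $h'$ be a positive function, with $h-h'\le\delta/6$ in case (S). For a uniform $R'$,
$$f(\lambda[\chi]-\tfrac\delta2\one+R'\rho\, e_i)\ge h+6(h-h')_+,\qquad i=1,\dots,n.$$
In case (S) take $R'=R$. In case (D) the left side is at least $c_0((\delta/2)^{n-1}R'\rho)^{1/n}$, which exceeds $7h$ for large $R'$, because $h^n\le K\rho$. Apply \eqref{conc} and \eqref{rank} to the form $\chi-\frac\delta2\omega+R'\rho\sqrt{-1}dz^1\wedge d\bar z^1$. Since $Lu=h-F^{i\bar j}\chi_{i\bar j}$, we obtain a version of the basic inequality of \cite{Gu, Sz}:
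\begin{equation}\label{Lu}
-Lu\ge\tfrac\delta2\cF+6(h-h')_+-R'\rho f_1 .
\end{equation}

Next put $G=|\nabla u|^2=\sum|u_k|^2$ and $H_i=\sum_k(|u_{ki}|^2+|u_{k\bar i}|^2)$. Differentiating \eqref{main} gives $\sum_i f_i(u_{i\bar ik}+\partial_k\chi_{i\bar i})=h_k$. The Bochner formula and \eqref{W1}, \eqref{W2} then imply
\begin{equation}\label{LG}
LG\ge\sum f_iH_i-G\sum f_i\theta_{i\bar i}-C\rho\sqrt G\,\cF .
\end{equation}

\begin{lemma}\label{step}
There are uniform constants $d_1>0$ and $C_*\ge1$ with the following property. Let $(u,h),(v,h')\in\cS$ be at distance at most $d_1$. If $|\nabla v|\le\Lambda\rho$ on $U$ for some $\Lambda\ge1$, then $|\nabla u|\le C_*\Lambda\rho$ on $U$.
\end{lemma}

\noindent{\em Proof of Lemma \ref{step}.} Let $A=\max\{C_0,(4K+4)/\delta\}$ and $\eta=1/(60A)$. By Lemma \ref{stab}(b) we can choose $d_1\le\delta/6$ so that $w=u-v$ satisfies $|w|\le\eta$. Consider
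$$Q=\log G+\Phi,\qquad \Phi=2\Psi+\alpha(u)+\psi(w),$$
where
$$\alpha(u)=-Au+\tfrac12u^2,\qquad\psi(w)=-\tfrac1{10}\log(2\eta+w).$$
On the ranges of $u$ and $w$ we have
\begin{equation}\label{ranges}
A\le-\alpha'\le2A\le-\psi'\le6A,\qquad\alpha''=1,\qquad\psi''=10\psi'^2 .
\end{equation}
Unless $G\equiv0$ on $U$, the function $Q$ has a maximum at a point of $U$ where $G>0$. We compute there.

Write $G_i=X_i+Y_i$, with $X_i=\sum_ku_{ki}u_{\bar k}$ and $Y_i=\sum_ku_{i\bar k}u_k$. Since $G_i=-G\Phi_i$, we have, as in B\l ocki's gradient estimate \cite{B},
$$\sum_k|u_{ki}|^2\ge\frac{|X_i|^2}{G}\ge G|\Phi_i|^2-2|\Phi_i||Y_i| .$$
For $k\ne i$ we have $u_{i\bar k}=-\chi_{i\bar k}$, so $|Y_i|\le|u_{i\bar i}||u_i|+K\sqrt G$. Adding $|u_{i\bar i}|^2$ and completing the square,
$$H_i\ge G|\Phi_i|^2-|\Phi_i|^2|u_i|^2-2K\sqrt G\,|\Phi_i| .$$
As $L\log G=LG/G-\sum f_i|\Phi_i|^2$, inequality \eqref{LG} gives
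\begin{equation}\label{logG}
L\log G\ge-\sum f_i\Big(\frac{|\Phi_i|^2|u_i|^2}{G}+\frac{2K|\Phi_i|}{\sqrt G}+\theta_{i\bar i}\Big)-\frac{C\rho}{\sqrt G}\cF .
\end{equation}
Now $\Phi_i=2\Psi_i+\alpha'v_i+(\alpha'+\psi')w_i$. By \eqref{ranges},
$$|\Phi_i|\le2|\psi'||w_i|+B,\qquad B:=(2K+2A\Lambda)\rho .$$
Since $|u_i|^2\le G$, it follows that
\begin{equation}\label{bad}
\frac{|\Phi_i|^2|u_i|^2}{G}+\frac{2K|\Phi_i|}{\sqrt G}\le10\psi'^2|w_i|^2+\frac{2B^2}{G}|u_i|^2+\frac{2K^2}{G}+\frac{2KB}{\sqrt G}.
\end{equation}

On the other hand, $Lw\le h-h'$ by \eqref{conc}, so $\psi'Lw\ge-6A(h-h')_+$. This term is cancelled by the corresponding term which \eqref{Lu} contributes to $\alpha'Lu$. Therefore
\begin{equation}\label{LPhi}
L\Phi\ge\Big(\frac{A\delta}2-2K\Big)\cF-2AR'\rho f_1+\sum f_i\big(2\theta_{i\bar i}+|u_i|^2+10\psi'^2|w_i|^2\big).
\end{equation}
We combine \eqref{logG}, \eqref{bad} and \eqref{LPhi}, using $\theta\ge0$ and the choice of $A$:
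$$0\ge LQ\ge\Big(2-\frac{2K^2}G-\frac{2KB+C\rho}{\sqrt G}\Big)\cF+\Big(1-\frac{2B^2}G\Big)\sum f_i|u_i|^2-2AR'\rho f_1 .$$
Because $\sum f_i|u_i|^2\ge f_1G$, the right side is positive if $G\ge C'\Lambda^2\rho^2$ for a large uniform $C'$. Hence $G\rho^{-2}\le C'\Lambda^2$ at the maximum point. The difference $Q-\log(G\rho^{-2})$ is uniformly bounded, and the lemma follows. \hfill Q.E.D.

\medskip
The last lemma is the usual continuity method on $(Y,\omega)$. No uniformity is claimed in it.

\begin{lemma}\label{cont}
Let $k_0,k_1$ be smooth positive functions and $k_t=(1-t)k_0+tk_1$. Let $\bar c>1$, and assume that $\chi$ is a subsolution for $\bar ck_0$ and for $\bar ck_1$, with some constants. Suppose that the problem
$$F(\chi_{u_t})=b_tk_t,\qquad \sup_Yu_t=0,\qquad b_t\in(0,\bar c],$$
has a smooth admissible solution at $t=0$ with $b_0\le1$. Then this solution extends to a continuous path of smooth admissible solutions on an interval $[0,T]$, where $T=1$ or $b_T=\bar c$. For each $t$ the solution $(u_t,b_t)$ is unique. If $k_1\ge k_0$, then $b_t\le1$ and $T=1$.
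\end{lemma}

\noindent{\em Proof of Lemma \ref{cont}.} The operator $L$ has index zero, its kernel consists of the constants, and its range does not contain the positive function $k_t$. So the implicit function theorem applies to the unknowns $(u_t,b_t)$. At a minimum of $u_t$ we find $b_tk_t\ge F(\chi)$, which bounds $b_t$ from below. While $b_t\le\bar c$, the function $0$ is a ${\mathcal C}$-subsolution, and Sz\'ekelyhidi's theorem \cite[Theorem 2]{Sz} bounds $u_t$ in $C^{2,\alpha}$. This gives closedness. Uniqueness follows from the strong maximum principle. Finally, at a maximum of $u_t-u_0$ we have $b_tk_t\le b_0k_0$, which proves the last statement. \hfill Q.E.D.

\medskip
\noindent{\em Proof of Theorem \ref{thm1}.} The bound on $|u|$ is Lemma \ref{stab}(a). We prove the other two in turn.

\smallskip
{\em The gradient estimate.} Let $h_0=F(\chi)$. The vectors $\lambda[\chi]$ lie in a compact subset of $\Gamma$ determined by $K$ and $\delta$. Hence $h_0\le C$ and $|\nabla h_0|\le C\rho$, and $\chi$ is a $(\delta_0,1)$-subsolution for $h_0$ with a uniform $\delta_0>0$. Put $\delta_1=\frac12\min\{\delta,\delta_0\}$ and
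\begin{equation}\label{h1}
h_1=\tfrac12\Big(h+h_0+\sqrt{(h-h_0)^2+\delta_1^2}\Big).
\end{equation}
Then $0\le h_1-\max\{h,h_0\}\le\delta_1$ and $|\nabla h_1|\le C\rho$. In case (S), $\chi$ is a $(\delta_1,R+1)$-subsolution for $h_1$. In case (D), we have $\cN_p(h_1^n\nu_\omega)\le C$ and $h_1^n\le C\rho$, and by \eqref{det} the form $\chi$ is a subsolution, with some constants, for every bounded function.

Apply Lemma \ref{cont}, with $\bar c$ close to $1$, to $(k_0,k_1)=(h_0,h_1)$ starting from the solution $0$, and to $(k_0,k_1)=(h,h_1)$ starting from $u$. Both paths reach $t=1$, where they meet by uniqueness. Along them the right hand side is at most $h_1$. After a uniform change of $K,\delta,R$, we have thus found a connected set ${\mathcal T}\subset\cS$ which contains $(0,h_0)$ and $(u,h)$.

Let $d_1$ and $C_*$ be given by Lemma \ref{step} for these parameters. The right hand sides occurring in ${\mathcal T}$ have the form $bk_t$ with $(b,t)\in[0,1]^2$, and in case (S) the functions $h,h_0,h_1$ are uniformly bounded. Together with Lemma \ref{stab}(c), this shows that ${\mathcal T}$ is covered by a uniform number $J$ of relatively open sets of diameter at most $d_1$. Since ${\mathcal T}$ is connected, so is the intersection graph of this cover. We can therefore pass from $(0,h_0)$ to $(u,h)$ within ${\mathcal T}$ in at most $J$ steps of length at most $d_1$. Lemma \ref{step} gives $|\nabla u|\le C_*^J\rho$.

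\smallskip
{\em The second order estimate.} This is a weighted form of the argument of \cite{HMW, Sz}, in which the splitting of the indices depends on the weight. Let $Z=e^{4\Psi}G$, which is now uniformly bounded. We have
$$\rho^4LZ=LG+8\operatorname{Re}\sum f_i\Psi_{\bar i}G_i+4G\,L\Psi+16G\sum f_i|\Psi_i|^2 .$$
Using \eqref{LG}, $|G_i|^2\le2GH_i$ and $G\le C\rho^2$, we get
$$LZ\ge\tfrac12\rho^{-4}\sum f_iH_i-C\cF,\qquad|Z_i|^2\le C(\rho^{-4}H_i+1).$$
Also $H_i\ge|u_{i\bar i}|^2\ge\frac12\lambda_i^2-K^2$. So there are uniform constants $\tau>0$ and $C_2$ with
\begin{equation}\label{LZ}
\tau LZ-2\tau^2\sum f_i|Z_i|^2\ge\frac{\tau}{8\rho^4}\sum f_i\lambda_i^2-C_2\cF .
\end{equation}
Define $A$ by $A\delta/2=(n+5)K+C_2+2$, and consider
$$Q=\log\lambda_1+(n+5)\Psi-Au+\tau Z .$$
It has a maximum at some $x_0\in U$. Let $\tilde g_{i\bar j}$ be the components of $\chi_u$ in our coordinates at $x_0$. The smooth function $\tilde\lambda=\tilde g_{1\bar1}/g_{1\bar1}$ is at most $\lambda_1$, with equality at $x_0$, so we may replace $\lambda_1$ by $\tilde\lambda$ in $Q$. At $x_0$, the vanishing of $dQ$ gives, with a uniform $D\ge1$,
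\begin{equation}\label{crit}
a_i:=\frac{|\partial_i\tilde g_{1\bar1}|}{\lambda_1}\le\tau|Z_i|+D\rho .
\end{equation}
At this point we set
$$\beta=\frac1{6D^2\rho^2},\qquad I=\{i:\ \beta f_i>f_1\ \mbox{ and }\ \lambda_i\ge-\beta\lambda_1\}.$$

Apply $\partial_1\partial_{\bar1}$ to \eqref{main}. By concavity and the standard formula for the second derivatives of a function of the eigenvalues (see \cite{HMW, Sz}),
$$\sum f_i\big(\partial_1\partial_{\bar1}\tilde g_{i\bar i}+\lambda_i\Rm_{i\bar i1\bar1}\big)\ge h_{1\bar1}+\sum_{i\in I}\frac{f_i-f_1}{\lambda_1-\lambda_i}|\partial_1\tilde g_{i\bar1}|^2 .$$
We also have $\partial_i\partial_{\bar i}\tilde\lambda=\partial_i\partial_{\bar i}\tilde g_{1\bar1}+\lambda_1\Rm_{i\bar i1\bar1}$. The differences $\partial_i\partial_{\bar i}\tilde g_{1\bar1}-\partial_1\partial_{\bar1}\tilde g_{i\bar i}$ and $\partial_i\tilde g_{1\bar1}-\partial_1\tilde g_{i\bar1}$ involve only $\chi$, and are $O(\rho)$ by \eqref{W2}. Since $0\le\lambda_1-\lambda_i\le n\lambda_1$, condition \eqref{W1} gives $(\lambda_1-\lambda_i)\Rm_{i\bar i1\bar1}\ge-n\lambda_1\theta_{i\bar i}$. For $i\in I$,
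$$\frac{f_i-f_1}{\lambda_1-\lambda_i}\ge\frac{1-\beta}{1+\beta}\,\frac{f_i}{\lambda_1},\qquad|\partial_1\tilde g_{i\bar1}|^2\ge(1-\beta)\lambda_1^2a_i^2-\frac{C\rho^2}\beta .$$
As $(1-\beta)^2/(1+\beta)\ge1-3\beta$, these facts imply
\begin{equation}\label{loglam}
L\log\tilde\lambda\ge-3\beta\sum_{i\in I}f_ia_i^2-\sum_{i\notin I}f_ia_i^2-n\sum f_i\theta_{i\bar i}-C\Big(\frac\rho{\lambda_1}+\frac{\rho^2}{\beta\lambda_1^2}\Big)\cF .
\end{equation}
If $i\notin I$, then $f_i\le f_1/\beta$ or $|\lambda_i|>\beta\lambda_1$. In both cases $f_i\le(\beta\lambda_1)^{-2}\sum_jf_j\lambda_j^2$. By \eqref{crit} and the choice of $\beta$,
$$3\beta\sum_{i\in I}f_ia_i^2+\sum_{i\notin I}f_ia_i^2\le2\tau^2\sum f_i|Z_i|^2+\cF+\frac{2nD^2\rho^2}{\beta^2\lambda_1^2}\sum f_j\lambda_j^2 .$$
Combine this with \eqref{loglam}, \eqref{LZ}, and \eqref{Lu} for $h'=h$. By the choice of $A$,
$$0\ge LQ\ge\Big(1-\frac{C\rho}{\lambda_1}-\frac{C\rho^4}{\lambda_1^2}\Big)\cF+\Big(\frac\tau{8\rho^4}-\frac{C\rho^6+AR'\rho}{\lambda_1^2}\Big)\sum f_j\lambda_j^2 .$$
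It follows that $\lambda_1\le C\rho^5$ at $x_0$. Hence $Q\le C$, that is, $\lambda_1\le C\rho^{n+5}$ on $U$. Since $|\lambda_i|\le n\lambda_1$ for all $i$, Theorem \ref{thm1} is proved. \hfill Q.E.D.

\section{The singular case}

Let $(X,\omega)$ be a compact connected normal K\"ahler space of dimension $n$. Thus $X$ is covered by local embeddings in open sets of ${\mathbb C}^N$, in which $\omega$ is the restriction of a K\"ahler metric. A form on $X$ is called smooth if it is locally the restriction of a smooth form. Nothing else is assumed about the singularities.

By Hironaka's theorem there is a composition of blow-ups $\pi:Y\to X$, with $Y$ smooth, which is an isomorphism over $\Xr$. The set $E=\pi^{-1}(X_{\rm sing})$ is the support of an effective divisor whose negative is $\pi$-ample. Let $s$ be the defining section of this divisor. We identify $\Xr$ with $Y\setminus E$, and write $\omega$ for $\pi^*\omega$. For a suitable Hermitian metric with $|s|\le1$ and a small $a>0$,
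\begin{equation}\label{hat}
\hat\omega=\omega+\ddbar\Psi_0,\qquad\Psi_0=a\log|s|^2,
\end{equation}
extends from $Y\setminus E$ to a K\"ahler metric on $Y$. We take for $\omega_Y$ a multiple of $\hat\omega$.

A smooth tensor on $\Xr$ will be called {\em moderate} if it and its first two derivatives, measured with $\hat\omega$, are bounded by a constant times a power of $|s|^{-1}$. Smooth forms on $X$ are moderate. Let $\chi$ be a moderate real $(1,1)$-form which is $\delta$-admissible on $\Xr$, with $-K\omega\le\chi\le K\omega$. Let $h>0$ be a moderate function. Denote by $\cP$ the set of bounded admissible functions in $C^\infty(\Xr)$. By analogy with the sup-slope of Guo-Song \cite{GS1}, put
$$\sigma=\sup_{v\in\cP}\ \inf_{\Xr}\frac{F(\chi_v)}h .$$

\begin{theorem}\label{thm2}
Assume one of the following:

{\rm (S$'$)} $h$ lies between two positive constants, and $\chi$ is a $(\delta,R)$-subsolution for $\sigma h$ on $\Xr$;

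{\rm (D$'$)} $f$ satisfies \eqref{det}, and $h\in L^q(\Xr,\omega^n)$ for some $q>n$.

\noindent Then $0<\sigma<\infty$, and there is $u\in\cP$ such that
$$F(\chi_u)=\sigma h\quad\mbox{on }\Xr .$$
It satisfies $|\nabla u|+|\ddbar u|\le C|s|^{-N}$ for some $C$ and $N$. If $v\in\cP$ solves $F(\chi_v)=ch$ for a constant $c$, then $c=\sigma$ and $v-u$ is constant.
\end{theorem}

We approximate $\omega$ by the K\"ahler metrics $\omega_\epsilon=\omega+\epsilon\hat\omega$, $0<\epsilon\le1$. Their curvature is in general unbounded, but it has the structure required in Theorem \ref{thm1}.

\begin{lemma}\label{weight}
The metrics $\omega_\epsilon$ lie in a fixed class $\cW$, and $\omega_\epsilon\ge c|s|^{N_0}\hat\omega$ for fixed $c,N_0>0$. For each $N$ there are constants $K',N'$, independent of $\epsilon$, and functions $\Psi_\epsilon\in C^\infty(Y\setminus E)$, such that \eqref{W1} holds for $(\omega_\epsilon,\Psi_\epsilon,K')$ and
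$$|s|^{-N}\le e^{-\Psi_\epsilon}\le K'|s|^{-N'},\qquad|\Rm(\omega_\epsilon)|_{\omega_\epsilon}+|\nabla\Psi_\epsilon|_{\omega_\epsilon}\le K'e^{-\Psi_\epsilon}.$$
\end{lemma}

\noindent{\em Proof of Lemma \ref{weight}.} We have $\omega\le\omega_\epsilon\le C\hat\omega$ and $\int_Y\omega^n>0$. So $\omega_\epsilon\in\cW$, with $\gamma$ a multiple of $\omega^n/\hat\omega^n$. Locally, $\gamma$ is comparable to the sum of the squared moduli of the $n\times n$ minors of $d\pi$. These have no common zero outside $E$, so the Nullstellensatz gives $\gamma\ge c|s|^{N_0}$. This proves the lower bound for $\omega_\epsilon$. The $\hat\omega$-derivatives of $\omega_\epsilon$ are bounded. Hence $\omega_\epsilon^{-1}$, the connection and curvature of $\omega_\epsilon$, and the gradient of
$$J_\epsilon=\log(\omega_\epsilon^n/\hat\omega^n)$$
are bounded by a fixed power of $|s|^{-1}$. Also $N_0\log|s|-C\le J_\epsilon\le C$.

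Over a local embedding of $X$, the map $(d\pi,{\rm id})$ realizes $(TY,\omega_\epsilon)$ as a holomorphic Hermitian subbundle of $\pi^*T{\mathbb C}^N\oplus(TY,\epsilon\hat\omega)$. The Chern curvature of this direct sum does not depend on $\epsilon$. Since curvature decreases in subbundles, there is a fixed $B\ge0$ such that the curvature of $\omega_\epsilon$ satisfies
$$\Rm(\xi,\bar\xi,\xi',\bar\xi')\le B|\xi|^2_{\hat\omega}|\xi'|^2_{\omega_\epsilon}.$$
In particular $\theta_\epsilon:=nB\hat\omega-\Ric(\omega_\epsilon)\ge0$. Completing a unit vector $\xi'=\xi'_1$ to an orthonormal basis, we find
$$\Rm(\xi,\bar\xi,\xi',\bar\xi')=\Ric(\omega_\epsilon)_{i\bar j}\xi^i\bar\xi^j-\sum_{k>1}\Rm(\xi,\bar\xi,\xi'_k,\bar\xi'_k)\ge-(\theta_\epsilon)_{i\bar j}\xi^i\bar\xi^j .$$
Now take $\Psi_\epsilon=J_\epsilon-C+M\Psi_0$. By \eqref{hat},
$$M\omega_\epsilon+\ddbar\Psi_\epsilon\ge M\hat\omega+\Ric(\hat\omega)-\Ric(\omega_\epsilon)\ge\theta_\epsilon$$
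for a large fixed $M$. This proves \eqref{W1}. The remaining bounds hold after increasing $M$. \hfill Q.E.D.

\medskip
Next we approximate the data. Let $\zeta_j=\zeta(\Psi_0+j)$, where $\zeta$ increases smoothly from $0$ on $(-\infty,0]$ to $1$ on $[1,\infty)$. Choose $\epsilon_j\to0$ such that $\epsilon_j\hat\omega\le\omega$ on the support of $\zeta_j$. Write $\omega_j=\omega_{\epsilon_j}$, let $F_j$ be the operator defined by $\omega_j$, and set
\begin{equation}\label{approx}
\chi_j=\zeta_j(\chi+K\epsilon_j\hat\omega)+(1-\zeta_j)K\omega_j,\qquad h^{(j)}=\zeta_jh+(1-\zeta_j)a_0 .
\end{equation}
Here $a_0=\inf h$ in case (S$'$), and $a_0=1$ in case (D$'$). These data are smooth on $Y$ and moderate uniformly in $j$. They converge to $\chi$ and $h$ in $C^\infty_{\rm loc}(\Xr)$. On every nonzero tangent vector of $\Xr$,
$$\frac\chi\omega\le\frac{\chi+K\epsilon_j\hat\omega}{\omega+\epsilon_j\hat\omega}\le\frac{\chi_j}{\omega_j}\le K .$$
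By the min-max principle, the ordered eigenvalues of $\chi_j$ relative to $\omega_j$ lie between those of $\chi$ relative to $\omega$ and the number $K$. So $\chi_j$ is $\delta$-admissible. If $\chi$ is a $(\delta,R)$-subsolution for $h$ and $a_0=\inf h$, then $\chi_j$ is one for $h^{(j)}$. In this last situation, when $\chi$ and $h$ are smooth on $X$, the same statements hold with $\zeta_j\equiv1$ and any $\epsilon_j\to0$.

\medskip
\noindent{\em Proof of Theorem \ref{thm2}.} We divide the argument into five steps.

\smallskip
{\em Step 1: the constant.} Suppose that $u\in\cP$ solves $F(\chi_u)=ch$. Then $c\le\sigma$. Let $v\in\cP$ satisfy $F(\chi_v)\ge c'h$, and put $w=(1-t)v+t\delta\Psi_0$ with $0<t<1$. Then
$$\chi_w=(1-t)\chi_v+t(\chi-\delta\omega)+t\delta\hat\omega,$$
so $F(\chi_w)\ge(1-t)c'h$. The function $w-u$ has a maximum in $\Xr$, where we find $(1-t)c'\le c$. Hence $c=\sigma$.

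\smallskip
{\em Step 2: passing to the limit.} Suppose that $u_j\in C^\infty(Y)$ are admissible solutions of
\begin{equation}\label{eqj}
F_j(\chi_j+\ddbar u_j)=c_jk^{(j)},\qquad\sup_Yu_j=0 .
\end{equation}
Assume that the $c_j$ stay in a compact subset of $(0,\infty)$, that the $k^{(j)}$ are uniformly moderate and converge in $C^\infty_{\rm loc}(\Xr)$ to a positive function $k$, and that (S) or (D) holds with fixed constants. By Lemma \ref{weight}, with $N$ large, Theorem \ref{thm1} applies with constants independent of $j$. Thus $|u_j|\le C$, and $|\nabla u_j|+|\ddbar u_j|\le C|s|^{-N''}$.

On a compact subset of $\Xr$ the eigenvalues are then bounded, and the value of $f$ is bounded below. So the eigenvalues stay in a compact subset of $\Gamma$, and the equation is uniformly elliptic. The complex Evans-Krylov estimate \cite{TWWY} and Schauder theory bound all derivatives of $u_j$ locally. Along a subsequence, $c_j\to c>0$ and $u_j\to u\in\cP$. The limit solves $F(\chi_u)=ck$ and has the stated growth.

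\smallskip
{\em Step 3: existence in case} (D$'$). By \eqref{det}, $\chi_j$ is a subsolution for every bounded function. Apply Lemma \ref{cont} with $k_0=F_j(\chi_j)$, $k_1=h^{(j)}$ and $u_0=0$. The maximum principle gives $b_t\le\max(k_0/k_t)$, so $T=1$ if $\bar c$ is large. This solves \eqref{eqj} with $k^{(j)}=h^{(j)}$. By the choice of $\epsilon_j$,
$$(h^{(j)})^n\omega_j^n\le C(h^n\omega^n+\hat\omega^n).$$
The density of the right side with respect to $\hat\omega^n$ is in $L^{q/n}$. So it only remains to bound $c_j$.

Integrating $nc_jh^{(j)}\le nK+\Delta_{\omega_j}u_j$ gives $c_j\le C$. For the lower bound, solve $(\omega_j+\ddbar\psi)^n=e_j(h^{(j)})^n\omega_j^n$ by \cite{Y}, and note that the normalizing constants $e_j$ are bounded below. At a minimum of $u_j-\delta\psi$,
$$\chi_j+\ddbar u_j\ge(\chi_j-\delta\omega_j)+\delta(\omega_j+\ddbar\psi).$$
Then \eqref{conc} and \eqref{det} give $c_j\ge c_0\delta e_j^{1/n}$. Steps 2 and 1 now yield the solution.

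\smallskip
{\em Step 4: existence in case} (S$'$). Multiplying $h$ by a constant, we may assume that $\sigma=1$, so that $\chi$ is a subsolution for $h$. Let $h_1^{(j)}$ be defined by \eqref{h1} from $h^{(j)}$ and $F_j(\chi_j)$. These functions are uniformly bounded and uniformly moderate. For any $\bar c>1$ sufficiently close to $1$, the form $\chi_j$ is a subsolution for $\bar ch_1^{(j)}$, with constants independent of $j$.

We apply Lemma \ref{cont} twice, first from $F_j(\chi_j)$ to $h_1^{(j)}$, and then from $h_1^{(j)}$ towards $h^{(j)}$. This gives solutions of \eqref{eqj} in which $k^{(j)}$ is a convex combination of $h_1^{(j)}$ and $h^{(j)}$, and
\begin{equation}\label{alt}
k^{(j)}\ge h^{(j)},\qquad c_j\le\bar c,\qquad k^{(j)}=h^{(j)}\ \mbox{ if }c_j<\bar c .
\end{equation}
At a minimum of $u_j$ we have $c_jk^{(j)}\ge F_j(\chi_j)\ge\delta$, so $c_j$ is bounded below. Along a subsequence, Step 2 gives $u\in\cP$ with $F(\chi_u)=ck\ge ch$. So far we have used only that $\chi$ is a subsolution for $h$. Since $\sigma=1$, we now get $c\le1<\bar c$. Hence $k=h$ by \eqref{alt}, and $c=1$ by Step 1.

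\smallskip
{\em Step 5: uniqueness.} Normalize $\sigma=1$. Let $u,v\in\cP$ be two solutions, with $\inf(u-v)=0$ and $|v|\le M$. For $0<t<1$ define $\phi$ on $\Xr$ by \eqref{phi}, and put $\phi_\epsilon=(1+\epsilon)\phi-\epsilon\Psi_0$. This function has compact sublevel sets in $Y\setminus E$, and
$$\omega_\epsilon+\ddbar\phi_\epsilon=(1+\epsilon)(\omega+\ddbar\phi).$$
Lemma \ref{point} is a pointwise statement, and here $h'=h$. So \eqref{contact} holds for $(\omega_\epsilon,\phi_\epsilon)$, with $\nu=\omega^n/\omega_Y^n$ or $\nu=h^n\omega^n/\omega_Y^n$, and with $b$ independent of $t$ and $\epsilon$.

Suppose that $|\{u-v<\tau\}|\le m(b)$ for some $\tau>0$, and put $r=(\tau-tM)/(t\delta)$. Then
$$\{\phi_\epsilon<(1+\epsilon)r\}\subset\{\phi<r\}\subset\{u-v<\tau\}.$$
Lemma \ref{aux} gives $\phi_\epsilon\ge(1+\epsilon)r-C_1$. Letting $\epsilon\to0$, we obtain $u-v\ge\tau-2tM-t\delta C_1$. For small $t$ this contradicts $\inf(u-v)=0$.

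Thus $|\{u-v<\tau\}|>m(b)$ for every $\tau>0$, and the set $\{u=v\}$ has positive measure. In particular $u-v$ attains its minimum in the connected manifold $\Xr$. By the strong maximum principle, $u=v$. \hfill Q.E.D.

\medskip
\noindent{\bf Remark 3.1.} The theorem makes no assertion about continuity at the singular points, and the exponents in Theorems \ref{thm1} and \ref{thm2} are not meant to be optimal.

\section{Examples}

In all the examples $(X,\omega)$ is a compact connected normal K\"ahler space. A solution means a bounded admissible function which is smooth on $\Xr$. In each case it is unique up to a constant, by Theorem \ref{thm2}.

\subsection{Hessian equations} Let $S_k$ be the $k$-th elementary symmetric function, normalized by $S_k(\one)=1$, and let $\Gamma_k=\{S_1>0,\dots,S_k>0\}$. The operator $f=S_k^{1/k}$ on $\Gamma_k$ satisfies (i)--(iii), and \eqref{det} by Maclaurin's inequality. Take $\chi=\omega$. Then for every $1\le k\le n$ and every smooth function $H$ on $X$, there is a unique $c>0$ for which
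$$(\omega+\ddbar u)^k\wedge\omega^{n-k}=c\,e^H\omega^n$$
has a solution. For smooth $X$ this is the theorem of Hou-Ma-Wu and Dinew-Ko\l odziej \cite{HMW, DK}. For $k=n$ it is contained in \cite{EGZ, P}.

\subsection{The $J$-equation and Hessian quotients} Let $1\le l<k\le n$. Let $\chi$ be a closed smooth real $(1,1)$-form on $X$ which is $\delta$-admissible for $\Gamma_k$, and put $\kappa=\int\chi^l\wedge\omega^{n-l}/\int\chi^k\wedge\omega^{n-k}$. Assume that
\begin{equation}\label{cone}
k\kappa\,\chi^{k-1}\wedge\omega^{n-k}-l\,\chi^{l-1}\wedge\omega^{n-l}\ge\delta\omega^{n-1}\quad\mbox{on }\Xr .
\end{equation}
Then the equation
$$\chi_u^l\wedge\omega^{n-l}=\kappa\,\chi_u^k\wedge\omega^{n-k}$$
has a solution. For smooth $X$ this is due to Song-Weinkove \cite{SW1} in the case $(k,l)=(n,n-1)$ of the $J$-equation, and to Sz\'ekelyhidi \cite{Sz} in general.

To see this, take $f=(S_k/S_l)^{1/(k-l)}$ on $\Gamma_k$ and $h=\kappa^{-1/(k-l)}$. As $T\to\infty$, the quotient $(S_k/S_l)(\lambda+Te_i)$ tends to $\partial_iS_k(\lambda)/\partial_iS_l(\lambda)$. By \eqref{cone} this exceeds $1/\kappa$ on the closure of the set of values of $\lambda[\chi]$, which is compact in $\Gamma_k$. Hence $\chi$ is a $(\delta',R)$-subsolution for $h$, for some $\delta'$ and $R$. Run Step 4 with $\zeta_j\equiv1$, so that $\chi_j$ is closed. Integrating \eqref{eqj} and using \eqref{alt},
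$$\frac{c_j^{\,k-l}}\kappa\le\frac{\int_Y\chi_j^k\wedge\omega_j^{n-k}}{\int_Y\chi_j^l\wedge\omega_j^{n-l}}\longrightarrow\frac1\kappa,$$
with equality on the left if $c_j<\bar c$. So $c_j<\bar c$ for large $j$, and $c_j\to1$. The limit is the desired solution, and $\sigma=1$ by Step 1.

\subsection{The deformed Hermitian-Yang-Mills equation} Let $\vartheta\in(0,\pi)$, and for a closed real $(1,1)$-form $\alpha$ put
$${\mathcal Z}(\alpha)=\int\operatorname{Re}(\alpha+\sqrt{-1}\omega)^n-\cot\vartheta\,\operatorname{Im}(\alpha+\sqrt{-1}\omega)^n .$$
Suppose that $\alpha$ is smooth on $X$, that ${\mathcal Z}(\alpha)=0$, and that
\begin{equation}\label{dhym}
\sum_{j\ne i}\arccot\lambda_j[\alpha]\le\vartheta-\delta\quad\mbox{on }\Xr,\qquad i=1,\dots,n.
\end{equation}
Then $\sum_i\arccot\lambda_i[\alpha+\ddbar u]=\vartheta$ has a solution. The subsolution theory for this equation on smooth manifolds goes back to Collins-Jacob-Yau \cite{CJY}.

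For the proof, let $b=1-\cot\vartheta$ and $\chi=\alpha+b\omega$. Define $f$ on $\Gamma_n$ implicitly by
$$\sum_i\arccot\Big(\frac{\mu_i}{f(\mu)}-b\Big)=\vartheta .$$
This function is smooth, symmetric and homogeneous of degree one, with $f_i>0$ and $0<f(\mu)\le\min\mu_i$. It is concave because the set $\{\sum\arccot\lambda_i\le\vartheta\}$ is convex \cite{Yu}. Up to a normalizing factor it thus satisfies (i)--(iii). The equation is $F(\chi_u)=1$, and \eqref{dhym} shows that $\chi$ is a $(\delta',R)$-subsolution for $h=1$.

Let $z(r)={\mathcal Z}(r\chi-b\omega)$, so that $z(1)=0$. With $\mu=\lambda[\chi]$ and $\ell_j=r\mu_j-b$,
$$z'(r)=\frac1{\sin\vartheta}\int\sum_i\mu_i\,\sin\Big(\vartheta-\sum_{j\ne i}\arccot\ell_j\Big)\prod_{j\ne i}\sqrt{1+\ell_j^2}\ \,\omega^n .$$
By \eqref{dhym} this is positive for $r\ge1/\bar c$, if $\bar c$ is close to $1$. Run Step 4 with $\zeta_j\equiv1$. By \eqref{alt}, the form $c_j^{-1}(\chi_j+\ddbar u_j)-b\omega_j$ has $\sum\arccot\lambda_i\le\vartheta$ relative to $\omega_j$, with equality if $c_j<\bar c$. Integrating over $Y$ and passing to the limit in cohomology, we get $z(1/c)\ge0$, with equality if $c<\bar c$. Therefore $c=1$, and the limit is the desired solution.

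\subsection{Balanced metrics on conifolds} Let
$$f(\lambda)=\prod_i\Big(\frac1{n-1}\sum_{j\ne i}\lambda_j\Big)^{1/n},$$
on the cone where all the factors are positive. It satisfies (i)--(iii) and \eqref{det}. Let $\omega_0$ be a moderate Hermitian metric on $\Xr$, uniformly equivalent to $\omega$, and define $\chi$ by $\chi\wedge\omega^{n-2}=\omega_0^{n-1}$. This form is moderate, bounded, and $\delta$-admissible for some $\delta>0$. Each $u\in\cP$ determines a Hermitian metric $\tilde\omega$ on $\Xr$ with
$$\tilde\omega^{n-1}=\omega_0^{n-1}+\ddbar u\wedge\omega^{n-2},\qquad F(\chi_u)=(\tilde\omega^n/\omega^n)^{(n-1)/n}.$$
It is balanced, or Gauduchon, whenever $\omega_0$ is. Thus case (D$'$) of Theorem \ref{thm2} extends the theorem of Tosatti-Weinkove \cite{TW} on prescribing $\tilde\omega^n$ to singular varieties.

For instance, suppose that $X$ has only ordinary double points, and that $\Xr$ carries a nowhere vanishing holomorphic $n$-form $\Omega$. Near a node $\{\sum z_i^2=0\}$ we have $|\Omega|_\omega^2\asymp|z|^{-2}$. So $h=|\Omega|_\omega^{2(n-1)/n}$ is moderate, and it belongs to $L^q$ for $q<n^2/(n-1)$. We conclude that every balanced $\omega_0$ as above can be deformed, by a bounded potential, to a balanced metric on $\Xr$ whose Chern-Ricci form vanishes.

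\end{document}
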